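\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,mathrsfs}

\def\A{{\mathbb A}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\CO{{\cal O}}
\def\CK{{\cal K}}
\def\CL{{\cal L}}
\def\CF{{\mathscr F}}
\def\CQ{{\mathscr Q}}
\def\CY{{\mathscr Y}}
\def\n{{\mathfrak n}}
\def\q{{\mathfrak q}}
\def\gr{{\mathfrak r}}
\def\gR{{\mathfrak R}}
\def\al{\alpha}
\def\ga{\gamma}
\def\Ga{\Gamma}
\def\La{\Lambda}
\def\om{\omega}
\def\Om{\Omega}
\def\ep{\varepsilon}
\def\ph{\varphi}
\def\bs{\backslash}
\def\Cl{{\rm Cl}}
\def\Gal{{\rm Gal}}
\def\Mat{{\rm Mat}}
\def\Nrd{{\rm Nrd}}
\def\ord{{\rm ord}}
\def\SO{{\rm SO}}
\def\SL{{\rm SL}}
\def\prf{\noindent{\bf Proof: }}
\def\qed{\hfill$\square$\vskip 10pt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

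\title{Indivisibility of Class Numbers in Fields of Mixed Signature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

For a number field $K$ let $h(K)$ be its class number and $D_K$ its discriminant. The signature of $K$ is the pair $(r_1,r_2)$ of the numbers of its real and complex places, and we call it \emph{mixed} if both numbers are positive. Let $p$ be an odd prime. The heuristics of Cohen, Lenstra and Martinet (\cite{CM90}) lead one to expect that in every signature of degree greater than one there are many fields with $p\nmid h(K)$. It is already a problem to show that there are infinitely many.

For imaginary quadratic fields this was done by Hartung (\cite{Har74}), using Kronecker's class number relation. Kohnen and Ono (\cite{KO99}) proved for $p\geq 5$ that
$$
\#\{K\ \text{imaginary quadratic}:|D_K|\leq X,\ p\nmid h(K)\}\gg\frac{\sqrt X}{\log X},
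$$
and the same bound for real quadratic fields is due to Ono (\cite{Ono99}) and Byeon (\cite{Bye01}). Local conditions were imposed by Bruinier (\cite{Bru99}), Wiles (\cite{Wil15}) and Beckwith (\cite{Bec17}). Naito (\cite{Nai91}) showed that, for a totally real field $F$ and all but finitely many $p$, infinitely many totally imaginary quadratic extensions of $F$ have relative class number prime to $p$. For recent work on such extensions see Ho\`ang (\cite{Hoa26}).

These results for $p\geq5$ depend on rational numbers, namely values of $L$-functions at non-positive integers, which occur in a trace formula or as coefficients of a modular form. If $K/F$ is a quadratic extension with $F$ totally real and $K$ of mixed signature, then $\zeta_K/\zeta_F$ vanishes at every non-positive integer, and its leading coefficient at zero gives the class number only in combination with a regulator.

Mixed signatures have been reached for small primes by the geometry of numbers. For $p=3$, Datskovsky and Wright (\cite{DW88}) treat quadratic extensions of an arbitrary number field. For the prime $2$, Ho, Shankar and Varma (\cite{HSV18}) treat every signature of odd degree. Genus theory also gives examples when $p$ divides the degree. Apart from this last case we know of no earlier result which, for a prime $p\geq5$, gives infinitely many fields of a fixed mixed signature with class number prime to $p$.

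In this paper we obtain such fields in every mixed signature of even degree. Note that the degree is even if and only if $r_1$ is. We write $v_p$ for the $p$-adic valuation.

\begin{theorem}\textnormal{(Main Theorem)}\label{thm:main}
Let $r_1>0$ be even and let $r_2\geq0$. There is a positive integer $h_0=h_0(r_1,r_2)$ such that for every odd prime $p$ the number of isomorphism classes of fields $K$ of signature $(r_1,r_2)$ with
$$
|D_K|\leq X\quad\text{and}\quad v_p(h(K))\leq v_p(h_0)
$$
is $\gg\sqrt X/\log X$ as $X\to\infty$. In particular, for all but finitely many primes $p$ there are infinitely many fields of signature $(r_1,r_2)$ whose class number is prime to $p$.
\end{theorem}

The implied constant depends on $p$ and on the signature. For $h_0$ one may take the class number of any field of signature $(r_1,r_2)$ which has a totally real subfield of index two. Together with Naito's theorem, which covers $r_1=0$, the last assertion holds in every signature of even degree.

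As an example, the field generated by a root of Lehmer's polynomial
$$
t^{10}+t^9-t^7-t^6-t^5-t^4-t^3+t+1
$$
has signature $(2,4)$, a totally real quintic subfield, and discriminant $36497^2$. Its root discriminant is less than $8.2$, while that of any field of degree at least $20$ exceeds $9$ (\cite{DyD80}). So it is its own Hilbert class field, and $h_0(2,4)=1$ is admissible.

The Main Theorem follows from a more precise statement over a fixed base field.

\begin{theorem}\label{thm:rel}
Let $F$ be a totally real number field and $K_0/F$ a quadratic extension such that $K_0$ has at least one real place. Let $p$ be an odd prime and $S_0$ a finite set of places of $F$ containing the infinite ones. Then there is a constant $C$ with the following property. For every prime ideal $\q$ of $F$ which is inert in $K_0$ and satisfies $N\q>C$ and $N\q\not\equiv-1\bmod p$, there is a quadratic extension $K/F$ such that

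(a) $K\otimes_FF_v\cong K_0\otimes_FF_v$ for all $v\in S_0$,

(b) $\q$ ramifies in $K$ and $|D_K|\leq C(N\q)^2$,

(c) $v_p(h(K))\leq v_p(h(K_0))$.
\end{theorem}

We now describe the proof, which uses neither $L$-values nor modular forms.

In Section \ref{sec:tori} we embed quadratic extensions of $F$ into a quaternion division algebra. Each embedding gives a flat torus in a compact arithmetic manifold $Y$. As in Eichler's theory of optimal embeddings, the tori come in packets whose cardinality is essentially a class number. We construct a cohomology class on $Y$, with coefficients modulo a power of $p$, whose period is the same on all tori of a packet. The period is a determinant of discrete logarithms of units, so the regulator has been replaced by an element of a finite ring. For $K_0$ we can arrange that this element is invertible. The class is a cup product of analogues of the Shimura class of Mazur (\cite{Maz77}). The relation between that class, closed geodesics and discrete logarithms of units appears in the work of Darmon, Harris, Rotger and Venkatesh (\cite{DHRV22}).

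In Section \ref{sec:compare} we show that a multiple of the period of the packet of $K_0$ is a sum of periods of packets of fields ramified at $\q$. The tori are special cycles in the sense of Millson (\cite{Mil76}) and Kudla and Millson (\cite{KM90}). However, the modularity theorem of \cite{KM90} concerns complex cohomology and says nothing about torsion classes. We use instead the finiteness of the homology, with finite coefficients, of one larger orthogonal group. Finite covers of $Y$ map to arithmetic quotients for this group in many ways, indexed by neighbouring lattices in the sense of Kneser (\cite{Kne57}). By the box principle two such families of maps give the same periods, and their difference is the required relation. The passage to a larger orthogonal group is modelled on the embedding trick from the theory of Borcherds products (see \cite{HM20}), and our cocycles are products of differences of signs like those of Zwegers (\cite{Zwe02}). The plan of finding one good field ramified at each prime in a set of positive density is that of \cite{KO99} and \cite{Bru99}.

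The method has two limitations. It produces new fields from a given one and does not produce the first one. So for the finitely many odd primes dividing $h_0$ we prove that the $p$-part of the class number is bounded along an infinite family, but not that it is trivial. Secondly, the finiteness of the sums in Section \ref{sec:compare} requires a quadratic form which is positive definite at every infinite place of $F$. Hence $F$ has to be totally real, and fields of odd degree, such as complex cubic fields, are not covered.

\section{Flat Tori in Quaternionic Manifolds}\label{sec:tori}

\subsection{Norm one tori and auxiliary primes}

From now on $F$, $K_0$, $p$ and $S_0$ are as in Theorem \ref{thm:rel}. Let $d=[F:\Q]$. We write $O_F$ for the ring of integers of $F$, $O_v$ for its completion at a finite place $v$, and $\A$ for the ring of finite adeles of $F$. Let $w_1,\dots,w_r$ be the real places of $F$ which split in $K_0$. By assumption $r\geq1$. We write $K_0=F(\sqrt\al)$ with $\al\in O_F$. Then $\al$ is positive at $w_1,\dots,w_r$ and negative at the other real places.

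For a quadratic extension $K/F$ put
$$
e(K)=v_p(h(K))-v_p(h(F)).
$$
Let $T$ be the algebraic group over $F$ of elements of $K$ of relative norm one. Let $U_{\max}$ be the maximal compact subgroup of $T(\A)$ and put $\Cl(T)=T(F)\bs T(\A)/U_{\max}$.

\begin{lemma}\label{lem:torus}
We have $v_p(|\Cl(T)|)=e(K)$.
\end{lemma}
\prf
Let $\sigma$ be the non-trivial automorphism of $K/F$. The inclusion and the map $z\mapsto z/\sigma(z)$ induce homomorphisms
$$
i:\Cl(T)\to\Cl(K),\qquad j:\Cl(K)\to\Cl(T),
$$
with $ji=2$ and $ij=1-\sigma$ in additive notation. Since $p$ is odd, $i$ is injective and $j$ is surjective on $p$-parts. So $i$ identifies the $p$-part of $\Cl(T)$ with the $(-1)$-eigenspace of $\sigma$ in the $p$-part of $\Cl(K)$. The $(+1)$-eigenspace is the $p$-part of $\Cl(F)$.
\qed

Let $\CQ$ be the set of prime ideals $\q$ of $F$ which are inert in $K_0$ and satisfy $N\q\not\equiv-1\bmod p$.

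\begin{lemma}\label{lem:density}
The set $\CQ$ has positive natural density.
\end{lemma}
\prf
Let $\tau\in\Gal(K_0(\mu_p)/F)$ be non-trivial on $K_0$ and let $c$ be the complex conjugation at $w_1$. Then $c$ is trivial on $K_0$ and acts on $\mu_p$ by inversion. Hence $\tau$ and $\tau c$ are both non-trivial on $K_0$, and at most one of them acts on $\mu_p$ by inversion. Now apply Chebotarev's theorem.
\qed

Let $E$ be the group of units of $K_0$ of relative norm one. Since $K_0$ has a real place, Dirichlet's theorem gives
$$
E=\{\pm1\}\times\ep_1^\Z\times\dots\times\ep_r^\Z.
$$

\begin{lemma}\label{lem:aux}
Let $m\geq1$. Outside any given finite set there are distinct prime ideals $\gr_1,\dots,\gr_r$ of $F$, split in $K_0$ and with $N\gr_i\equiv1\bmod p^m$, and prime ideals $\gR_i$ of $K_0$ above them, such that $\ep_j$ is a $p$-th power modulo $\gR_i$ if and only if $j\neq i$.
\end{lemma}
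\prf
If an element of $E$ has a $p$-th root in $K_0$, then this root is a unit whose relative norm is a $p$-th root of unity in $F$, so it lies in $E$. Hence the $\ep_j$ are independent in $K_0^\times/K_0^{\times p}$.

Let $J=K_0(\mu_{p^m})$. The kernel of $K_0^\times/K_0^{\times p}\to J^\times/J^{\times p}$ is $H^1(\Gal(J/K_0),\mu_p)$. This group vanishes, because the abelian group $\Gal(J/K_0)$ contains a complex conjugation, which acts on $\mu_p$ by inversion. By Kummer theory there is therefore an automorphism $\sigma_i$ of $J(\ep_1^{1/p},\dots,\ep_r^{1/p})$ over $J$ which moves $\ep_i^{1/p}$ and fixes the other roots. Choose for $\gR_i$ a prime ideal of $K_0$ of degree one, unramified over $F$, whose Frobenius class is that of $\sigma_i$.
\qed

\subsection{The manifold and its cohomology class}

Put $e=e(K_0)$ and
$$
A=\Z/p^{e+1}\Z.
$$
Let $B$ be a quaternion algebra over $F$ whose ramified places are the real places other than $w_1,\dots,w_r$, together with one or two finite places which are inert in $K_0$. The number of finite places is chosen so as to make the total even. Then $B$ is a division algebra. No ramified place splits in $K_0$, so $K_0$ embeds into $B$. Fix $x_0\in B$ with $x_0^2=\al$, identify $K_0$ with $F(x_0)$, and let $\CO$ be a maximal order of $B$ containing the ring of integers of $K_0$. Let $G$ be the algebraic group over $F$ of elements of $B$ of reduced norm one.

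Choose $\n\in\CQ$ lying over an odd rational prime which is unramified in $F$. Choose $\gr_1,\dots,\gr_r$ as in Lemma \ref{lem:aux} with $m=e+1$. We take all these primes coprime to $2\al$ and to the discriminant of $B$. For $v=\gr_i$ we identify $\CO_v$ with $\Mat_2(O_v)$ in such a way that $K_0$ consists of diagonal matrices, the upper left entry giving the embedding into the completion at $\gR_i$.

We define a compact open subgroup $\CK=\prod_v\CK_v$ of $G(\A)$ as follows.
\begin{itemize}
\item For $v=\n$, the group $\CK_v$ consists of the elements of $\SL_2(O_v)\subset\CO_v$ congruent to $1$ modulo $\n$.
\item For $v=\gr_i$, it consists of the elements of $\SL_2(O_v)$ which are upper triangular modulo $\gr_i$.
\item For all other $v$, it is the group of elements of $\CO_v$ of reduced norm one.
\end{itemize}
Let $\Ga=G(F)\cap\CK$. Through the places $w_1,\dots,w_r$ this group acts on a product $H=H_1\times\dots\times H_r$ of hyperbolic planes. We shall need the following standard facts.

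\begin{proposition}\label{pro:facts}
(a) (Strong Approximation) We have $G(\A)=G(F)\CK$.

(b) The group $\Ga$ is torsion free and $Y=\Ga\bs H$ is a compact oriented manifold of dimension $2r$.

(c) Let $v\nmid2$ be a finite place at which $B$ splits and let $\beta\in O_v^\times$. The elements $x\in\CO_v$ of trace zero with $x^2=\beta$ form a single orbit under conjugation by $\SL_2(O_v)$. If $\beta$ is not a square, then each such element of $B_v$ lies in exactly one maximal order of $B_v$.
\end{proposition}
\prf
Statement (a) holds since $B$ splits at an infinite place, and $\Ga$ is discrete and cocompact since $B$ is a division algebra; see \cite{Vig80}, Chapters III and IV. The group $\CK_\n$ is torsion free by the choice of $\n$. For (c), note that $O_v[x]$ is an \'etale $O_v$-algebra, so every $x$-stable lattice in $F_v^2$ is free of rank one over it. This gives conjugacy under ${\rm GL}_2(O_v)$, and the determinant can be corrected because the norm map $O_v[x]^\times\to O_v^\times$ is surjective. If $\beta$ is not a square, then $O_v[x]$ is the valuation ring of an unramified extension, and all $x$-stable lattices are homothetic.
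\qed

For each $i$ fix a surjective homomorphism $\log_i:(O_F/\gr_i)^\times\to A$. Applying it to the upper left entry of the $\gr_i$-component gives a homomorphism $u_i:\CK\to A$. We regard its restriction to $\Ga$ as an element of $H^1(Y,A)$ and put
$$
\om=u_1\cup\dots\cup u_r\in H^r(Y,A).
$$

\subsection{Packets of tori}

Let $V\subset B$ be the space of elements of trace zero, with the quadratic form
$$
Q(x)=x^2/\al.
$$
We write $(\cdot,\cdot)$ for the symmetric bilinear form with $(x,x)=Q(x)$. The group $G$ acts on $V$ by conjugation, and we denote this action by $x\mapsto gx$. We have $Q(x_0)=1$. The space $V$ has signature $(2,1)$ at $w_1,\dots,w_r$ and is positive definite at the other real places. We realise $H_i$ as one sheet of the hyperboloid $Q=-1$ in $V\otimes_{w_i}\R$.

Let $x\in V$ be such that $\xi=Q(x)$ is totally positive. Then
$$
F(x)\cong F(\sqrt{\al\xi})
$$
is a quadratic extension of $F$ in which the same real places split as in $K_0$. The stabiliser $T_x$ of $x$ in $G$ is its norm one torus. The set
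$$
H_x=\{z\in H:(x,z_i)=0\text{ for }i=1,\dots,r\}
$$
is a product of $r$ geodesics. We orient the $i$-th geodesic so that the half plane $(x,z_i)>0$ lies on its left. The stabiliser $\Ga_x$ has finite index in the group of units of $F(x)$ of relative norm one, and it acts on $H_x$ as a lattice of translations. So $C_x=\Ga_x\bs H_x$ is an oriented $r$-dimensional torus, immersed in $Y$. If $\eta_1,\dots,\eta_r$ is a positively oriented basis of $\Ga_x$, then the period of $\om$ over $C_x$ is
\begin{equation}\label{eqn:det}
\om[C_x]=\det\big(u_i(\eta_j)\big)_{i,j}.
\end{equation}

By a \emph{test function} we mean a $\CK$-invariant, locally constant, compactly supported function $\ph:V(\A)\to\Z$. For totally positive $\xi\in F$ we define
$$
Z(\ph,\xi)=\sum_{x\in\Ga\bs V,\ Q(x)=\xi}\ph(x)\,\om[C_x]\ \in A,
$$
and for all other $\xi$ we put $Z(\ph,\xi)=0$. The sum is finite. Indeed, each orbit has a representative $x$ for which $H_x$ meets a fixed compact subset of $H$. Such $x$ are bounded at all infinite places, and they lie in a lattice if $\ph(x)\neq0$.

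\begin{lemma}\label{lem:hasse}
Let $x,x'\in V$ with $Q(x)=Q(x')$ totally positive. If $x'\in G(F_v)x$ for all finite places $v$ with at most one exception, then $x'\in G(F)x$.
\end{lemma}
\prf
By the Skolem--Noether Theorem we have $x'=\beta x\beta^{-1}$ for some $\beta\in B^\times$. At a finite place $v$ with $x'\in G(F_v)x$ the element $\Nrd(\beta)$ is a local norm from $F(x)$. This is also true at the real places, since $B$ ramifies at those which do not split in $F(x)$, so that $\Nrd(\beta)$ is positive there. By Hilbert reciprocity $\Nrd(\beta)$ is a local norm at the remaining place as well. By Hasse's norm theorem it is the norm of some $t\in F(x)$. Then $\beta t^{-1}\in G(F)$ maps $x$ to $x'$.
\qed

We call $\Ga\bs(V\cap\CK x)$ the \emph{packet} of $x$, and we put $U_x=T_x(\A)\cap\CK$.

\begin{lemma}\label{lem:packet}
The packet of $x$ is in bijection with $T_x(F)\bs T_x(\A)/U_x$. All its members $x'$ satisfy $\om[C_{x'}]=\om[C_x]$.
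\end{lemma}
\prf
Given $t\in T_x(\A)$, write $t=\ga^{-1}k$ with $\ga\in G(F)$ and $k\in\CK$, and put $x_t=\ga x=kx$. The $\Ga$-orbit of $x_t$ depends only on the double coset of $t$. If $x'=kx$ is rational, then $x'=\ga x$ for some $\ga\in G(F)$ by Lemma \ref{lem:hasse}, and $t=\ga^{-1}k$ lies in $T_x(\A)$. So every member of the packet arises in this way.

Suppose that $t'=\ga'^{-1}k'$ and $x_{t'}=\delta x_t$ with $\delta\in\Ga$. Then $\tau=\ga'^{-1}\delta\ga$ lies in $T_x(F)$ and $t'=\tau t\,(k^{-1}\delta^{-1}k')$. The last factor lies in $U_x$. This proves the bijection.

Since $T_x$ is commutative and $\ga=kt^{-1}$, we have $\ga\eta\ga^{-1}=k\eta k^{-1}$ for $\eta\in T_x(F)$. Hence conjugation by $\ga$ maps $\Ga_x$ onto $\Ga_{x_t}$ and preserves the values of the $u_i$. It also preserves the orientations, as $\ga$ has reduced norm one. The second claim now follows from (\ref{eqn:det}).
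\qed

Let $S$ be the set consisting of the finite places in $S_0$, those dividing $2\al$ or the discriminant of $B$, and $\n,\gr_1,\dots,\gr_r$. Put $M=V\cap\CO$. For $v\notin S$ the lattice $M_v$ is unimodular, and we put $\Om_v=M_v$. For $v\in S$ the compact set $\CK_vx_0$ is open in the quadric $Q=1$. So we can choose a power $\mathfrak m_v$ of the maximal ideal of $O_v$ such that the $\CK_v$-stable compact open set
$$
\Om_v=\CK_vx_0+\mathfrak m_vM_v
$$
satisfies
\begin{equation}\label{eqn:square}
Q(\Om_v)\subset O_v^{\times2}\qquad(v\in S)
\end{equation}
and
\begin{equation}\label{eqn:orbit}
\Om_v\cap\{Q=1\}=\CK_vx_0.
\end{equation}
By Proposition \ref{pro:facts}(c), equation (\ref{eqn:orbit}) holds for $v\notin S$ too. Let $\Om=\prod_v\Om_v$, and let $1_\Om$ be its characteristic function.

\begin{proposition}\label{pro:periods}
(a) Let $\ph$ be a test function with $Z(\ph,\xi)\neq0$. Then the field $K=F(\sqrt{\al\xi})$ satisfies $e(K)\leq e$.

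(b) We have $Z(1_\Om,1)\neq0$.
\end{proposition}
\prf
The sum $Z(\ph,\xi)$ splits into sums over packets, on each of which $\ph$ is constant. By Lemma \ref{lem:packet} the contribution of the packet of $x$ is a multiple of the order of $T_x(F)\bs T_x(\A)/U_x$. This group maps onto $\Cl(T_x)$. By Lemma \ref{lem:torus} it follows that $Z(\ph,\xi)\in p^{e(K)}A$, which gives (a).

By (\ref{eqn:orbit}), the sum $Z(1_\Om,1)$ extends over the packet of $x_0$ only. The group $U_{x_0}$ agrees with $U_{\max}$ at all places except $\n$, and its index in $U_{\max}$ is $N\n+1$, which is prime to $p$. Hence the cardinality of the packet has $p$-adic valuation $e$, and $\Ga_{x_0}$ has index prime to $p$ in $E$. By (\ref{eqn:det}) the period $\om[C_{x_0}]$ is therefore a unit multiple of
$$
\det\big(\log_i(\ep_j\bmod\gR_i)\big)_{i,j}.
$$
By Lemma \ref{lem:aux} this matrix is diagonal and invertible modulo $p$. So $Z(1_\Om,1)$ is $p^e$ times a unit of $A$.
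\qed

\section{Comparing Packets}\label{sec:compare}

\subsection{A finiteness property of periods}

Let $W=F^4$ with the quadratic form $Q(y)=y_1^2+\dots+y_4^2$. Let $\La=O_F^4$ and let $\hat\La$ be its closure in $W(\A)$. We consider the orthogonal sum $V'=V\oplus W$, on which $G$ acts through the first summand. It has signature $(6,1)$ at $w_1,\dots,w_r$ and is positive definite at the other real places. Let $H_i'$ be the sheet of the hyperboloid $Q=-1$ in $V'\otimes_{w_i}\R$ which contains $H_i$, and put $H'=H'_1\times\dots\times H'_r$. Let $G'$ be the subgroup of $\SO(V')(F)$ preserving all these sheets. It has finite index, and $\Ga$ acts on $V'$ through $G'$.

By the \emph{genus} we mean the orbit of the compact open set $\Om\times\hat\La\subset V'(\A)$ under $\SO(V')(\A)$. For $\CL$ in the genus let $\Ga_\CL$ be its stabiliser in $G'$. This is an arithmetic group. We use two classical finiteness theorems:
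\begin{itemize}
\item the genus consists of finitely many $G'$-orbits (Borel, \cite{Bor63});
\item the homology groups of an arithmetic group with coefficients in $A$ are finite (Borel and Serre, \cite{BS73}).
\end{itemize}

For $u\in V'$ and $z\in H'$ let $\chi_{u,i}(z)$ be $1$ if $(u,z_i)>0$ and $0$ otherwise. For $z^0,\dots,z^r\in H'$ put
$$
\kappa_u(z^0,\dots,z^r)=\prod_{i=1}^r\big(\chi_{u,i}(z^i)-\chi_{u,i}(z^{i-1})\big).
$$
This is the cup product of the coboundaries of the functions $\chi_{u,i}$. So it is a cocycle in the complex of $\Z$-valued functions on tuples of points of $H'$. For $g\in G'$ we have $\kappa_{gu}(gz^0,\dots,gz^r)=\kappa_u(z^0,\dots,z^r)$. For $\CL$ in the genus and totally positive $\nu\in F$ define
$$
\Theta_{\CL,\nu}=\sum_{u\in V'\cap\CL,\ Q(u)=\nu}\kappa_u.
$$

On each tuple this sum is finite. Indeed, if $\kappa_u$ does not vanish on the tuple, then for each $i$ the vector $u$ is orthogonal to some point $z$ of a fixed geodesic segment in $H'_i$. The form $Q(u)+2(u,z)^2$ is positive definite, uniformly for $z$ in the segment, and it takes the value $w_i(\nu)$ at $u$. So $u$ is bounded at $w_i$. It is also bounded at the definite places, and it lies in a lattice.

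Thus $\Theta_{\CL,\nu}$ is a $\Ga_\CL$-invariant cocycle. Evaluating it on the orbit of a base point we obtain a class
$$
[\Theta_{\CL,\nu}]\in H^r(\Ga_\CL,\Z),
$$
which does not depend on the base point.

\begin{lemma}\label{lem:dual}
There is a class $c\in H_r(\Ga,A)$ with the following property. For every test function $\ph$ and every $\xi\in F$, the $\Ga$-invariant cocycle
$$
\sum_{x\in V,\ Q(x)=\xi}\ph(x)\kappa_x
$$
on $H$ takes the value $Z(\ph,\xi)$ on $c$.
\end{lemma}
\prf
If $Q(x)$ is not totally positive, then either $x=0$ or $Q(x)\leq0$ at one of the places $w_i$. In both cases some $\chi_{x,i}$ is constant on $H$, and so $\kappa_x$ vanishes on $H$.

Now let $Q(x)$ be totally positive. We view $\kappa_x$ as a singular cochain on $H$ by evaluating it on the vertices of a simplex. The coboundary of $\chi_{x,i}$ represents the Thom class of the cooriented hypersurface $(x,z_i)=0$. These $r$ hypersurfaces meet transversally in $H_x$, so $\kappa_x$ represents the Thom class of $H_x$. Hence the sum of the $\kappa_{\ga x}$ over $\ga\in\Ga/\Ga_x$ represents the Poincar\'e dual of $C_x$ in $H^r(Y,\Z)=H^r(\Ga,\Z)$, up to a sign depending only on $r$. The lemma holds with $c=\pm\,\om\cap[Y]$.
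\qed

\begin{proposition}\label{pro:finite}
There is a finite set $\CF$ of $A$-valued functions on the set of totally positive elements of $F$ with the following property. Let $I$ be a finite $\CK$-set and let $(\CL_a)_{a\in I}$ be a family in the genus with $k\CL_a=\CL_{ka}$ for all $k\in\CK$. For $y\in W$ define the test function
$$
\ph_y(x)=\#\{a\in I:(x,y)\in\CL_a\},
$$
where $(x,y)$ denotes the vector with components $x$ and $y$. Then the function
\begin{equation}\label{eqn:P}
P(\nu)=\sum_{y\in W}Z\big(\ph_y,\nu-Q(y)\big)
\end{equation}
belongs to $\CF$.
\end{proposition}
\prf
The sum (\ref{eqn:P}) is finite because $W$ is totally positive definite. Let $\CF$ be the additive group generated by the functions
$$
\nu\mapsto\langle[\Theta_{\CL,\nu}],c'\rangle,
$$
where $\CL$ runs through the genus and $c'$ through $H_r(\Ga_\CL,A)$. Members of the genus in the same $G'$-orbit give the same functions. By the two finiteness theorems, $\CF$ is finite.

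For $z\in H$ and $u=x+y$ with $x\in V$, $y\in W$ we have $(u,z_i)=(x,z_i)$. So $\kappa_u=\kappa_x$ on $H$, and there
$$
\sum_{a\in I}\Theta_{\CL_a,\nu}=\sum_{y\in W}\ \sum_{x\in V,\ Q(x)=\nu-Q(y)}\ph_y(x)\kappa_x.
$$
By Lemma \ref{lem:dual} the value of this $\Ga$-invariant cocycle on $c$ is $P(\nu)$.

On the other hand, let $\Ga_a$ be the stabiliser of $a\in I$ in $\Ga$. It has finite index in $\Ga$ and maps to $\Ga_{\CL_a}$. The part of the left hand side which belongs to the $\Ga$-orbit of $a$ is the corestriction from $\Ga_a$ to $\Ga$ of the pull-back of $\Theta_{\CL_a,\nu}$. Its value on $c$ is therefore $\langle[\Theta_{\CL_a,\nu}],c_a\rangle$, where $c_a$ is the image in $H_r(\Ga_{\CL_a},A)$ of the transfer of $c$ to $\Ga_a$. The class $c_a$ does not depend on $\nu$. Summing over the orbits we get $P\in\CF$.
\qed

It is essential that $\CF$ does not depend on the family $(\CL_a)$.

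\subsection{Neighbouring lattices}

Let $\q\notin S$ be a prime ideal which is inert in $K_0$. Put $q=N\q$ and let $\pi$ be a uniformiser of $O_\q$. Let $L$ be a unimodular $O_\q$-lattice and let $a$ be a non-zero isotropic vector of $L/\pi L$. By Hensel's lemma $a$ has an isotropic lift $\tilde a\in L$. We put
$$
L^a=\{u\in L:(u,a)=0\},\qquad L_a=L^a+O_\q\,\pi^{-1}\tilde a.
$$
Here and below, a pairing with a vector of $L/\pi L$ is taken in the residue field. The lattice $L_a$ is Kneser's neighbour of $L$. It is unimodular, it depends only on the line spanned by $a$, and $L\cap L_a=L^a$. Since $\q$ is odd, all unimodular lattices on a given quadratic space over $F_\q$ are conjugate under its special orthogonal group (\cite{OM63}, \S92).

Let $I$ be the set of non-zero isotropic vectors of $M_\q/\pi M_\q$. It consists of $q+1$ lines with the origin removed. Fix a non-zero isotropic vector $b\in\La/\q\La$. For $a\in I$ let $\CL_a$ be the subset of $V'(\A)$ which agrees with $\Om\times\hat\La$ away from $\q$ and whose component at $\q$ is the neighbour $(M_\q\oplus\La_\q)_{a+b}$. This family satisfies the hypotheses of Proposition \ref{pro:finite}. We denote the corresponding function (\ref{eqn:P}) by $P_b$, so that
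\begin{equation}\label{eqn:PinF}
P_b\in\CF.
\end{equation}

We write $\La^b$ and $\La_b$ for the $O_F$-lattices in $W$ which agree with $\La$ away from $\q$ and with $(\La_\q)^b$ and $(\La_\q)_b$ at $\q$. The lattice $\La_b$ is everywhere locally isometric to $\La$. We define three test functions $\ph^{(0)},\ph^{(1)},\ph^{(2)}$, which do not depend on $b$. Away from $\q$ each is the characteristic function of $\prod_{v\neq\q}\Om_v$. Their components at $\q$ are
\begin{align*}
\ph^{(0)}_\q(x)&=1_{M_\q}(x)\cdot\#\{a\in I:(x,a)=0\},\\
\ph^{(1)}_\q(x)&=1_{M_\q}(x)\cdot\#\{a\in I:(x,a)=1\},\\
\ph^{(2)}_\q(x)&=\frac1{q-1}\,\#\{a\in I:x\in(M_\q)_a\smallsetminus M_\q\}.
\end{align*}

\begin{lemma}\label{lem:weights}
For $y\in W$ the test function $\ph_y$ of the family $(\CL_a)$ is given by
$$
\ph_y=\begin{cases}
\ph^{(0)}&\text{if }y\in\La^b,\\
\ph^{(1)}&\text{if }y\in\La\smallsetminus\La^b,\\
\ph^{(2)}&\text{if }y\in\La_b\smallsetminus\La^b.
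\end{cases}
$$
If $y\notin\La\cup\La_b$, then every $x$ in the support of $\ph_y$ lies in $\Om_v$ for all $v\neq\q$ and satisfies $\ord_\q Q(x)=-1$.
\end{lemma}
\prf
Only the place $\q$ needs attention. The elements of $(M_\q\oplus\La_\q)_{a+b}$ are the vectors with components
$$
x=x'+t\pi^{-1}\tilde a,\qquad y=y'+t\pi^{-1}\tilde b,
$$
where $x'\in M_\q$, $y'\in\La_\q$, $t\in O_\q$ and $(x',a)+(y',b)=0$.

We have $y\in\La_\q$ if and only if $\pi$ divides $t$. For such $y$ the condition on $x$ is that $x\in M_\q$ and $(x,a)=-(y,b)$. As $I$ is stable under scalars, this gives the first two cases.

Now let $t$ be a unit. Then $y$ determines the residue classes of $t$ and of $(y',b)$, and $y\in(\La_\q)_b$ if and only if $(y',b)=0$. In that case the condition on $x$ is
$$
x\in(M_\q)^a+t\pi^{-1}\tilde a.
$$
As $a$ runs through the non-zero vectors of one isotropic line, these cosets form a partition of $(M_\q)_a\smallsetminus M_\q$. This gives the third case. If instead $(y',b)\neq0$, then $(x',a)\neq0$, and
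$$
Q(x)=Q(x')+2t\pi^{-1}(x',\tilde a)
$$
has valuation $-1$.
\qed

Put $Z_j(\xi)=Z(\ph^{(j)},\xi)$ and $\Delta=Z_0-Z_1-Z_2$. By Lemma \ref{lem:weights} we have
\begin{equation}\label{eqn:expand}
\begin{split}
P_b(\nu)={}&\sum_{y\in\La}Z_1(\nu-Q(y))+\sum_{y\in\La_b}Z_2(\nu-Q(y))\\
&+\sum_{y\in\La^b}\Delta(\nu-Q(y))+R_b(\nu),
\end{split}
\end{equation}
where
$$
R_b(\nu)=\sum_{y\in W\smallsetminus(\La\cup\La_b)}Z\big(\ph_y,\nu-Q(y)\big).
$$

\begin{lemma}\label{lem:delta}
We have $\Delta(1)=-(q+1)Z(1_\Om,1)$.
\end{lemma}
\prf
Let $x\in V$ satisfy $Q(x)=1$ and $x\in\Om_v$ for all $v\neq\q$.

Suppose first that $x\in M_\q$. The orthogonal complement of $x$ in $M_\q/\pi M_\q$ consists of the elements which anticommute with $x$. On it $Q$ is a non-zero multiple of the norm form of the quadratic extension generated by $x$ over the residue field. This extension is a field because $\q$ is inert in $K_0$. So none of the $q+1$ isotropic lines is orthogonal to $x$, and
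$$
\ph^{(0)}(x)=0,\qquad\ph^{(1)}(x)=q+1.
$$
It follows that $Z_0(1)=0$ and $Z_1(1)=(q+1)Z(1_\Om,1)$.

It remains to show that $\ph^{(2)}(x)=0$ in all cases. Identify $\CO_\q$ with $\Mat_2(O_\q)$ so that $a$ is strictly upper triangular. Then $(M_\q)_a$ is the set of elements of trace zero in the maximal order
$$
\begin{pmatrix}O_\q&\pi^{-1}O_\q\\ \pi O_\q&O_\q\end{pmatrix},
$$
which is adjacent to $\CO_\q$ in the Bruhat--Tits tree. By (\ref{eqn:orbit}) and Lemma \ref{lem:hasse} we have $x=\ga x_0$ with $\ga\in G(F)$. By Proposition \ref{pro:facts}(c), the only maximal order of $B_\q$ containing $x$ is therefore $\ga\CO_\q\ga^{-1}$. Its distance from $\CO_\q$ is even, since $\ga$ has determinant one. Hence $x\notin(M_\q)_a$ for all $a\in I$, and $Z_2(1)=0$.
\qed

\subsection{A relation between packets}

Let $g$ be the number of isometry classes of lattices in $W$ which are everywhere locally isometric to $\La$. It is finite (\cite{OM63}, \S103). Put
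$$
n_0=g\,|\CF|+1,\qquad\nu_0=2+n_0^2,
$$
and let $\CY$ be the finite set of all $y\in\La$ such that $\nu_0-Q(y)$ is totally positive. For $1\leq n\leq n_0$ put
$$
\lambda_n=(1,n,0,0)\in\La,\qquad\text{so that}\quad Q(\lambda_n)=1+n^2.
$$
None of these data depends on $\q$.

\begin{lemma}\label{lem:choice}
If $N\q$ is large enough, then for each $1\leq n\leq n_0$ there is a non-zero isotropic vector $b_n\in\La/\q\La$ such that
$$
\CY\cap\La^{b_n}=\CY\cap O_F\lambda_n.
$$
\end{lemma}
\prf
We have $\La\cap F\lambda_n=O_F\lambda_n$. So if $N\q$ is large, then $Q(\lambda_n)\notin\q$, and no $y\in\CY\smallsetminus O_F\lambda_n$ is congruent modulo $\q$ to a multiple of $\lambda_n$. The orthogonal complement of $\lambda_n$ in $\La/\q\La$ is then a non-degenerate ternary space, which has $q+1$ isotropic lines. Each $y\in\CY\smallsetminus O_F\lambda_n$ defines a non-zero linear form on this space, so it is orthogonal to at most two of these lines. If $q+1>2|\CY|$, then some line remains, and we take $b_n$ on it.
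\qed

\begin{proposition}\label{pro:relation}
Let $\q$ be inert in $K_0$ and of sufficiently large norm $q$. Then there are $1\leq n<n'\leq n_0$ such that, with $\nu=2+n^2$,
$$
2(q+1)\,Z(1_\Om,1)=R_{b_n}(\nu)-R_{b_{n'}}(\nu).
$$
\end{proposition}
\prf
To each $n$ we attach the function $P_{b_n}$ and the isometry class of $\La_{b_n}$. By (\ref{eqn:PinF}) there are fewer than $n_0$ possibilities for this pair. So there are $n<n'$ with
$$
P_{b_n}=P_{b_{n'}}\quad\text{and}\quad\La_{b_n}\cong\La_{b_{n'}}.
$$
We compare the expansions (\ref{eqn:expand}) for $b_n$ and $b_{n'}$ at $\nu=2+n^2$. Their first sums are the same, and so are their second sums.

In the third sums only vectors $y$ with $\nu-Q(y)$ totally positive contribute. These vectors lie in $\CY$. For $b_n$ they are, by Lemma \ref{lem:choice}, the vectors $y=j\lambda_n$ with $j\in O_F$ and
$$
j^2(1+n^2)<2+n^2
$$
at all real places. If $j\neq0$, then all conjugates of the algebraic integer $j^2-1$ lie in the interval $(-1,1)$, so $j=\pm1$. The third sum for $b_n$ is therefore $\Delta(\nu)+2\Delta(1)$.

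For $b_{n'}$ the vectors are $y=j\lambda_{n'}$ with $j^2(1+n'^2)<2+n^2$ at all real places. Then all conjugates of $j$ lie in $(-1,1)$, so $j=0$, and the third sum is $\Delta(\nu)$. We conclude that
$$
2\Delta(1)+R_{b_n}(\nu)-R_{b_{n'}}(\nu)=0.
$$
The proposition follows from Lemma \ref{lem:delta}.
\qed

\subsection{Class numbers in fields of mixed signature}

\noindent{\bf Proof of Theorem \ref{thm:rel}: }
Let $\q\in\CQ$ have sufficiently large norm $q$. Then $2(q+1)$ is a unit in $A$. By Propositions \ref{pro:periods}(b) and \ref{pro:relation} we have $R_b(\nu)\neq0$ for some $b$ and some rational integer $\nu\leq\nu_0$. So there is $y\notin\La\cup\La_b$ such that
$$
Z(\ph_y,\xi)\neq0,\qquad\text{where}\quad\xi=\nu-Q(y).
$$
In particular $\xi$ is totally positive, and $\xi=Q(x)$ for some $x\in V$ in the support of $\ph_y$. Put $K=F(\sqrt{\al\xi})$. By Proposition \ref{pro:periods}(a) we have $e(K)\leq e(K_0)$, which is statement (c).

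By Lemma \ref{lem:weights} and (\ref{eqn:square}), the number $\xi$ is the square of a unit at each $v\in S$, it is integral away from $\q$, and $\ord_\q\xi=-1$. Since $\xi$ is also totally positive, we get (a), and we see that $\q$ ramifies in $K$.

All conjugates of $\xi$ are at most $\nu_0$. So the integral ideal $\xi\q$ has norm at most $\nu_0^dq$. At the places in $S$ the relative discriminants of $K$ and $K_0$ agree. The other finite places do not divide $2\al$. Hence the relative discriminant of $K/F$ divides the product of that of $K_0/F$ with $\q$ and $\xi\q$. It follows that
$$
|D_K|\leq|D_{K_0}|\,\nu_0^d\,q^2,
$$
which completes the proof of (b).
\qed

We can now deduce the Main Theorem, which we restate with the value of $h_0$ made explicit.

\begin{theorem}\textnormal{(Main Theorem)}
Let $r_1>0$ be even and let $r_2\geq0$. Then there is a field $K_0$ of signature $(r_1,r_2)$ which has a totally real subfield of index two. For every such field and every odd prime $p$, the number of isomorphism classes of fields $K$ of signature $(r_1,r_2)$ with $|D_K|\leq X$ and $v_p(h(K))\leq v_p(h(K_0))$ is $\gg\sqrt X/\log X$ as $X\to\infty$.
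\end{theorem}
\prf
Put $d=r_1/2+r_2$. There is a totally real field $F$ of degree $d$, for instance a subfield of $\Q(\mu_\ell)$ for a prime $\ell\equiv1\bmod 2d$. By weak approximation there is $\al\in F$ which has valuation one at some prime ideal and is positive at exactly $r_1/2$ real places. Then $F(\sqrt\al)$ has signature $(r_1,r_2)$.

Now let $K_0/F$ be any extension of the kind described. Apply Theorem \ref{thm:rel} with $S_0$ the set of infinite places, and put $t=\sqrt{X/C}$. By Lemma \ref{lem:density} there are $\gg t/\log t$ primes $\q\in\CQ$ with $t/2<N\q\leq t$. For large $X$ each of them ramifies in a quadratic extension $K/F$ of signature $(r_1,r_2)$ with $|D_K|\leq X$ and $v_p(h(K))\leq v_p(h(K_0))$.

For large $X$ we also have $(t/2)^3>X$, so a given extension is ramified at no more than two of these primes. Finally, a field $K$ admits at most $d$ embeddings of $F$, so at most $d$ of the extensions are isomorphic to one another as fields. The theorem follows.
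\qed

In order to remove the exceptional primes by this method, one has to find for each of them a single field to start from. We have not been able to do this in general. The heuristics of \cite{CM90} suggest that it is possible over every base field.

\begin{conjecture}
Let $F$ be a totally real field, $p$ an odd prime and $\Sigma$ a non-empty set of real places of $F$. Then there is a quadratic extension $K_0/F$ with $e(K_0)=0$ in which a real place splits if and only if it lies in $\Sigma$.
\end{conjecture}

\begin{thebibliography}{99}

\bibitem{Bec17} O. Beckwith, \emph{Indivisibility of class numbers of imaginary quadratic fields}, Res. Math. Sci. 4 (2017), Paper 20.

\bibitem{Bor63} A. Borel, \emph{Some finiteness properties of adele groups over number fields}, Publ. Math. IH\'ES 16 (1963), 5--30.

\bibitem{BS73} A. Borel and J.-P. Serre, \emph{Corners and arithmetic groups}, Comment. Math. Helv. 48 (1973), 436--491.

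\bibitem{Bru99} J. H. Bruinier, \emph{Nonvanishing modulo $\ell$ of Fourier coefficients of half-integral weight modular forms}, Duke Math. J. 98 (1999), 595--611.

\bibitem{Bye01} D. Byeon, \emph{Indivisibility of class numbers and Iwasawa $\lambda$-invariants of real quadratic fields}, Compositio Math. 126 (2001), 249--256.

\bibitem{CM90} H. Cohen and J. Martinet, \emph{\'Etude heuristique des groupes de classes des corps de nombres}, J. Reine Angew. Math. 404 (1990), 39--76.

\bibitem{DHRV22} H. Darmon, M. Harris, V. Rotger and A. Venkatesh, \emph{The derived Hecke algebra for dihedral weight one forms}, Michigan Math. J. 72 (2022), 145--207.

\bibitem{DW88} B. Datskovsky and D. J. Wright, \emph{Density of discriminants of cubic extensions}, J. Reine Angew. Math. 386 (1988), 116--138.

\bibitem{DyD80} F. Diaz y Diaz, \emph{Tables minorant la racine $n$-i\`eme du discriminant d'un corps de degr\'e $n$}, Publ. Math. Orsay, 1980.

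\bibitem{Har74} P. Hartung, \emph{Proof of the existence of infinitely many imaginary quadratic fields whose class number is not divisible by 3}, J. Number Theory 6 (1974), 276--278.

\bibitem{HSV18} W. Ho, A. Shankar and I. Varma, \emph{Odd degree number fields with odd class number}, Duke Math. J. 167 (2018), 995--1047.

\bibitem{Hoa26} T. Ho\`ang, \emph{Relative class numbers of CM extensions: valuation bounds and indivisibility}, arXiv:2611.36495.

\bibitem{HM20} B. Howard and K. Madapusi Pera, \emph{Arithmetic of Borcherds products}, Ast\'erisque 421 (2020), 187--297.

\bibitem{Kne57} M. Kneser, \emph{Klassenzahlen definiter quadratischer Formen}, Arch. Math. 8 (1957), 241--250.

\bibitem{KO99} W. Kohnen and K. Ono, \emph{Indivisibility of class numbers of imaginary quadratic fields and orders of Tate--Shafarevich groups of elliptic curves with complex multiplication}, Invent. Math. 135 (1999), 387--398.

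\bibitem{KM90} S. Kudla and J. Millson, \emph{Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables}, Publ. Math. IH\'ES 71 (1990), 121--172.

\bibitem{Maz77} B. Mazur, \emph{Modular curves and the Eisenstein ideal}, Publ. Math. IH\'ES 47 (1977), 33--186.

\bibitem{Mil76} J. Millson, \emph{On the first Betti number of a constant negatively curved manifold}, Ann. of Math. 104 (1976), 235--247.

\bibitem{Nai91} H. Naito, \emph{Indivisibility of class numbers of totally imaginary quadratic extensions and their Iwasawa invariants}, J. Math. Soc. Japan 43 (1991), 185--194.

\bibitem{OM63} O. T. O'Meara, \emph{Introduction to Quadratic Forms}, Springer, 1963.

\bibitem{Ono99} K. Ono, \emph{Indivisibility of class numbers of real quadratic fields}, Compositio Math. 119 (1999), 1--11.

\bibitem{Vig80} M.-F. Vign\'eras, \emph{Arithm\'etique des alg\`ebres de quaternions}, Lecture Notes in Math. 800, Springer, 1980.

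\bibitem{Wil15} A. Wiles, \emph{On class groups of imaginary quadratic fields}, J. London Math. Soc. 92 (2015), 411--426.

\bibitem{Zwe02} S. Zwegers, \emph{Mock theta functions}, thesis, Utrecht, 2002.

\end{thebibliography}

\end{document}
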